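\documentclass[10pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\tn}[1]{{|\!|\!| #1 |\!|\!|}}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cR}{\mathcal R}
\newcommand{\cI}{\mathcal I}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cB}{\mathcal B}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\ur}{u_{\rm r}}
\newcommand{\one}{\mathbf 1}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\gap}{\operatorname{gap}}

\title{Maximum norm convergence analysis of the immersed boundary MAC scheme for an elastic membrane in a three-dimensional Navier--Stokes fluid}
\author{Claude}
\date{Autonomous unpublished manuscript}

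\begin{document}
\maketitle

\begin{abstract}
The immersed boundary method is observed to be first-order accurate for thin elastic membranes, but a proof for the coupled problem has been missing. We show that the classical fully discrete method attains this order, up to an arbitrarily small loss, for a closed nonlinearly elastic membrane in a three-dimensional periodic Navier--Stokes fluid. If the exact solution is piecewise smooth, the elastic energy is strongly convex along it, and $\Delta t\le h^{1+5\kappa}$, then the error of every marker at every time step and the $l^2(l^2)$ error of the velocity are $O(h^{1-2\kappa})$ for every small $\kappa>0$. The delta function has width proportional to $h$, the elastic force is explicit, and nothing is assumed about the computed membrane. We remove the pressure jump by averaging along dual edges, as in the reconstructed MAC scheme, and construct an auxiliary velocity whose kink lies just outside the computed membrane. An energy estimate localized at the scale $h^{1/2}$ is then coupled with a duality estimate in weak norms.
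\end{abstract}

\noindent\textbf{Key words.} immersed boundary method, MAC scheme, Navier--Stokes equations, pressure-robust reconstruction, maximum norm error estimate

\smallskip
\noindent\textbf{AMS subject classifications.} 65M06, 65M12, 65M15, 74F10, 76D05

\section{Introduction}
The immersed boundary (IB) method of Peskin \cite{P72,P02} is among the most widely used tools for fluid--structure interaction. The fluid equations are solved on a fixed Cartesian grid, often by the marker and cell (MAC) scheme, and the structure is carried by Lagrangian markers. The two exchange force and velocity through a regularized delta function a few cells wide. The pressure and the velocity gradient jump across a membrane, and computations have long shown first-order accuracy (see, e.g., \cite{LP,P02}).

Parts of this observation have been proved. In 2008, Mori \cite{Mori} established the convergence of the velocity for two-dimensional stationary Stokes flow, and Liu and Mori \cite{LM} derived $L^p$ estimates. Finite element versions were studied by Saito and Sugitani \cite{SS} and by Heltai and Lei \cite{HL}. In these works the interface and the force on it are given. Tong \cite{Tong} estimated the regularization error for a moving string in two-dimensional Stokes flow. There is no grid in his model, and he either assumes uniform bounds on the regularized string or truncates its high frequencies. Milewski and Peskin \cite{MP} proved convergence for a particle in a two-dimensional Navier--Stokes fluid, with the width of the delta function fixed. They record that convergence for the fully coupled singular problem is unproved. Most recently, Fern\'andez, Li and Olshanskii \cite{FLO} treated a deforming solid, but with a different method, a semidiscrete cut finite element method of degree at least three.

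In this paper we treat the fully coupled and fully discrete IB method in three dimensions. We prove in Theorem \ref{main} that, for every small $\kappa>0$ and $\Delta t\le h^{1+5\kappa}$, the markers $X_k^n$ and the velocity $W^n$ satisfy
\begin{equation}\label{intro}
\max_{n,k}|X_k^n-X(s_k,t^n)|+\Big(\sum_n\Delta t\,\|W^n-u^n\|^2\Big)^{1/2}=O(h^{1-2\kappa}).
\end{equation}

Our starting point is the reconstructed MAC (RMAC) scheme of Li, Li, Li and Rui \cite{RMAC}, which was designed for smooth single-phase flow. They average the load along dual edges, so that a gradient becomes exactly a discrete gradient. The pressure then splits off, and the discrete velocity is compared with an auxiliary function built from face averages. We apply this averaging to the regularized momentum equation, where it removes even a discontinuous pressure. For B-spline kernels the resulting operator is the composite kernel of Gruninger and Griffith \cite{GG}; see also \cite{Bao}. It may be used in the scheme or only in the proof, so the classical IB method is covered.

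Three obstacles remain. First, the gradient of the interpolated velocity has an $O(1)$ error on the membrane. Second, grid-scale oscillations of the markers are almost invisible to the fluid and need not be damped. Third, the kink limits the energy error to $O(h^{1/2})$, and in three dimensions such a bound would allow a patch of diameter $h^{1/2}$ to crumple into a single cell. Our main contributions are the following.
\begin{itemize}
\item We construct an auxiliary velocity whose kink follows a smooth outer envelope of the computed membrane. No interpolation stencil meets the kink, so no damping of grid-scale modes is needed.
\item We derive a first-order estimate in weak norms. The test functions are single layer potentials on a nearby parallel surface, and inertia is absorbed into a correction of the position error.
\item We localize the energy estimate to discs of radius about $h^{1/2}$, which yields the maximum norm bound. The energy flux into a disc is of critical size. It is controlled by the weak norm estimate and by letting the radius grow in time.
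\end{itemize}

Several tools are borrowed. The relative energy is that of Dafermos \cite{Daf}. The idea of moving the kink of a comparison field to the perturbed interface comes from Fischer and Hensel \cite{FH}. The parabolic character of the single layer formulation underlies the well-posedness theory in \cite{LT,MRS,GKMS,TW}. Weighted norms centred at a point go back to Nitsche \cite{Nit}, and our use of the maximal function follows Acerbi and Fusco \cite{AF}.

Section 2 contains the model and the notation. Section 3 introduces the reconstruction and the scheme, and proves the stability of two model problems in weighted norms. Section 4 contains the error analysis, and Section 5 concludes. The consistency lemma and two lemmas on weighted norms are proved in the appendices.

We write $C$ and $c$ for positive constants that may depend on $\mu$, $T$, $\kappa$, the exact solution and the data in (A1)--(A4) below. They never depend on $h$, $\Delta t$ or the time level.

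\section{The Problem and Some Preliminaries}
Let $\Omega=\mathbb R^3/\mathbb Z^3$. The reference membrane $\Sigma\subset\mathbb R^3$ is a smooth closed connected surface, with geodesic distance $|s-s'|$ and tangential gradient $\nabla_\Sigma$. The $L^2$ inner products on $\Omega$ and $\Sigma$ are $(\cdot,\cdot)$ and $\langle\cdot,\cdot\rangle$. The energy density $\cE(s,A)$ is smooth on $\Sigma\times\mathbb R^{3\times3}$, and $\sigma=\partial_A\cE$. Find $u$, $p$ and $X:\Sigma\times[0,T]\to\mathbb R^3$ such that
\begin{equation}\label{model}
\left\{\begin{aligned}
&u_t+\nabla\cdot(u\otimes u)-\mu\Delta u+\nabla p=g+\int_\Sigma F(s,t)\,\delta(x-X(s,t))\,ds,\\
&\nabla\cdot u=0,\qquad X_t=u(X,t),\\
&\langle F,\psi\rangle=-\langle\sigma(s,\nabla_\Sigma X),\nabla_\Sigma\psi\rangle\quad\text{for all }\psi\in H^1(\Sigma)^3 .
\end{aligned}\right.
\end{equation}
Here $\mu>0$ is the viscosity and $g$ is a body force. We make four assumptions.

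\smallskip\noindent\textbf{(A1)} The map $X$ is smooth, and $X(\cdot,t)$ embeds $\Sigma$ in $\Omega$. Its image $\Gamma(t)$ encloses a region $\Omega^-(t)$ with outer normal $\nu$. The velocity is continuous, and $u,p,g$ are smooth in $(x,t)$ up to the boundary on each side of the membrane.

\smallskip\noindent\textbf{(A2)} The Hessian $\partial_A^2\cE$ is bounded. For all $A$, and all $(s,B)$ in a neighbourhood of the set of values of $(s,\nabla_\Sigma X)$,
\[
\cE(s;A|B):=\cE(s,A)-\cE(s,B)-\sigma(s,B):(A-B)\ge c|A-B|^2 .
\]
This holds for the Hookean law $\frac12|A|^2$ and for every uniformly convex law with bounded Hessian. It implies that $\mathbb H=\partial_A^2\cE(s,\nabla_\Sigma X)$ is positive definite.

\smallskip\noindent\textbf{(A3)} The delta function is $\delta_h(x)=h^{-3}\prod_i\varphi(x_i/h)$. The profile $\varphi\in C^1_c(\mathbb R)$ is even, and $\sum_{j\in\mathbb Z}\varphi(x-j)=1$, $\sum_{j\in\mathbb Z}(x-j)\varphi(x-j)=0$. Peskin's four-point function and the B-splines of degree at least two are examples.

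\smallskip\noindent\textbf{(A4)} The labels $s_k\in\Sigma$ are the vertices of a shape-regular triangulated surface, which the closest point projection maps bijectively onto $\Sigma$. Its edge lengths lie between two fixed multiples of $h$.

\smallskip
We identify each triangle $\tau$ with its projection and choose one of its vertices $s_\tau$. Let $\pi f$ be the piecewise affine interpolant of $f$. Its gradient on the flat triangles is $\nabla_\tau f$, regarded as a piecewise constant function on $\Sigma$. The flat area element is $a_h\,ds$. For any constant $f_0$ we have \cite{DE}
\begin{equation}\label{tri}
|a_h-1|\le Ch,\qquad|\nabla_\tau f-\nabla_\Sigma\pi f|\le Ch|\nabla_\tau f|,\qquad h|\nabla_\tau f|\le C\max_{s_k\in\tau}|f(s_k)-f_0|,
\end{equation}
and $\|\pi f-f\|_{W^{1,\infty}}=O(h)$ for smooth $f$.

Divide $\Omega$ into cubes of side $h$. The pressure is stored at their centres, and the $i$th velocity component at the centres of the faces normal to the $i$th axis. Let $D_j$ and $\mathcal P_j$ be the difference quotient and the average over the two points at distance $h/2$ in direction $j$. They define $\nabla_h$, $\nabla_h\cdot$, $\Delta_h$ and
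\[
N_h(v)_i=\sum_jD_j(\mathcal P_jv_i\,\mathcal P_iv_j),\qquad V_h=\{v:\nabla_h\cdot v=0\}.
\]
Let $\Delta t=T/N$, $t^n=n\Delta t$ and $d_tf^n=(f^n-f^{n-1})/\Delta t$.

The discrete inner product is $(\cdot,\cdot)_h$. The symbol $\|\cdot\|$ is the $L^2$ norm on $\Omega$, on $\Sigma$ or on the grid, according to its argument. We put $\|f\|_w=\|w^{1/2}f\|$ and $\|v\|_{1,h}=\|v\|+\|\nabla_hv\|$, and recall that
\begin{equation}\label{sob}
\|v\|_{l^6}+h^{1/2}\|v\|_{l^\infty}\le C\|v\|_{1,h}.
\end{equation}
In pointwise bounds and integrals, $|v|$ and $|\nabla_hv|$ denote maxima over the grid points within distance $Ch$. A \emph{local mean} at $x$ is an average over $B(x,Ch)$, or over the grid points in this ball, with a signed density of size $O(h^{-3})$ and total mass one.

\section{Pressure-Robust Reconstruction and the Stability}
In this section we define the reconstruction and the scheme. We then introduce weighted norms and prove the stability of the two linear problems that govern the error in weak norms.

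\subsection{The Reconstruction}
Let $\mathscr A_j$ be the average over a centred segment of length $h$ in direction $j$. For a scalar grid function put $\cJ_0f(x)=h^3\sum_yf(y)\delta_h(x-y)$. For a grid velocity put
\[
(\cJ_0v)_i=\cJ_0v_i,\qquad(\cR v)_i=\mathscr A_i\cJ_0v_i,\qquad(\cI v)_i=\Big(\prod_{j\ne i}\mathscr A_j\Big)\cJ_0v_i .
\]
The adjoint $\cR^*g$ is the RMAC load \cite{RMAC} of $\delta_h*g$, and $\cI^*g$ consists of the face averages of $\delta_h*g$.

\begin{lem}\label{rec}
\textup{(a)} For every distribution $q$ we have $\cR^*\nabla q=\nabla_h(\delta_h*q)$. If $v\in V_h$, then $\nabla\cdot\cR v=0$. If $\nabla\cdot f=0$, then $\cI^*f\in V_h$.

\textup{(b)} Each $\cJ\in\{\cJ_0,\cR,\cI\}$ and its adjoint are local means that are exact on affine functions. Moreover, $\partial_j(\cJ v)_i$ is a local mean of $D_jv_i$, and $D_j(\cJ^*f)_i$ is a local mean of $\partial_jf_i$. Finally, $(f,\partial_j(\cJ v)_i)=(f',D_jv_i)_h$, where $f'$ is a local mean of $f$.
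\end{lem}
\begin{proof}
The identity $D_i=\partial_i\mathscr A_i$ gives the first claim, and the second is its adjoint. It also gives $\nabla_h\cdot\cI^*f=\mathscr A_1\mathscr A_2\mathscr A_3\,\delta_h*\nabla\cdot f$.

Averaging a profile over a unit interval preserves (A3). Thus all three operators have tensor product kernels whose profiles satisfy (A3). For such a profile, $\hat\varphi(x)=\sum_{j\ge0}\varphi'(x-\frac12-j)$ is bounded and has compact support, and
\[
\sum_jf_j\,\varphi'(x-j)=\sum_j(f_{j+1}-f_j)\,\hat\varphi(x-j-\tfrac12).
\]
The choice $f_j=j$ shows that the integer translates of $\hat\varphi$ sum to one, so $\int\hat\varphi=1$. Together with $D_j=\partial_j\mathscr A_j$ this proves (b).
\end{proof}
In particular, any two of $\cJ_0v$, $\cR v$ and $\cI v$ differ by at most $Ch|\nabla_hv|$.

\subsection{The Scheme}
Fix $\cJ\in\{\cJ_0,\cR\}$. The first choice is the classical IB method, and the second is its gradient-preserving variant. Let $X_h^n$ be the piecewise affine function with nodal values $X_k^n$. The nodal forces are
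\[
F_k^n=-\frac{\partial}{\partial X_k^n}\int_\Sigma\cE(s_\tau,\nabla_\tau X_h^n)\,a_h\,ds .
\]
Set $W^0=\cI^*u^0$ and $X_h^0=\pi X^0$. For $n\ge1$ find $W^n$, $Z^n$ and $X_k^n$ such that
\begin{equation}\label{scheme}
\left\{\begin{aligned}
&d_tW^n+N_h(W^{n-1})-\mu\Delta_hW^n+\nabla_hZ^n=\cR^*g^n+\cJ^*\sum_kF_k^{n-1}\delta(\cdot-X_k^{n-1}),\\
&\nabla_h\cdot W^n=0,\qquad d_tX_k^n=\cJ W^n(X_k^{n-1}).
\end{aligned}\right.
\end{equation}
Each step is one linear Stokes problem, so $W^n$ and $X_h^n$ exist and are unique. Write $\sigma_h[f]=a_h\sigma(s_\tau,\nabla_\tau f)$. Then for all $v\in V_h$
\begin{equation}\label{weak}
(d_tW^n+N_h(W^{n-1}),v)_h+\mu(\nabla_hW^n,\nabla_hv)_h+\langle\sigma_h[X_h^{n-1}],\nabla_\tau(\cJ v\circ X_h^{n-1})\rangle=(g^n,\cR v).
\end{equation}

\subsection{Weighted Norms and Stability}
Fix $0<\kappa\le1/40$. With a constant $K\ge1$ to be chosen at the end, set
\begin{equation}\label{scales}
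\Lambda=h^{-\kappa},\qquad\rho=\Lambda^2h,\qquad\eta=h^{7/8},\qquad r_n^2=\Lambda^3h\exp(Kt^n).
\end{equation}
\emph{From now on $\Delta t\le\Lambda^{-5}h$, the constants $C$ and $c$ do not depend on $K$, and $h$ is below a threshold that may depend on $K$.} Thus $h\ll\rho\ll\eta\ll r_n\ll1$, and
\begin{equation}\label{rel}
\rho^2\le h\eta,\qquad\Lambda\rho\le r_n^2,\qquad Khr_n^2\le\rho^2,\qquad Kr_n^2\le1 .
\end{equation}
Let $b(x,t)$ be a smooth function that equals the signed distance near $\Gamma(t)$, is negative inside and is positive outside.

Let $r$ be one of the $r_n$, let $s_0\in\Sigma$, and put $x_0=X(s_0,t)$. Set $\gamma_0=r$, and let $\gamma_1,\dots,\gamma_6$ be the functions $\sin2\pi(x-x_0)_i$ and $1-\cos2\pi(x-x_0)_i$. Our weights are
\[
\gamma=\Big(\sum_j\gamma_j^2\Big)^{1/2}\simeq r+|x-x_0|,\qquad\omega=r^\kappa\gamma^{-2-\kappa}.
\]
On $\Sigma$ they are composed with $X$, so that $\gamma\simeq r+|s-s_0|$ at all times. The weights change by a bounded factor over a distance $O(r)$ and over a time step. We have $|\nabla^j\omega|\le C\omega\gamma^{-j}$ and
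\begin{equation}\label{wt}
\omega\le\gamma^{-2}\le C\Lambda^{1/2}\omega,\qquad\int_\Sigma\omega+\int_\Omega\gamma^{-2}\le C,\qquad\int_{\{|b|\le\ell\}}\omega\le C\ell .
\end{equation}
All constants are uniform in $r$ and $s_0$. On both $\Omega$ and $\Sigma$ define
\[
\|f\|_{[a]}=\|f\|_{H^{a-1}}+\sum_j\|\gamma_jf\|_{H^a},\qquad
\|f\|_{(a)}=\inf_{f=f_*+\sum_j\gamma_jf_j}\Big(\|f_*\|_{H^{a+1}}+\sum_j\|f_j\|_{H^a}\Big).
\]
By the Hahn--Banach theorem, $\|\cdot\|_{(a)}$ is equivalent to the dual norm of $\|\cdot\|_{[-a]}$. A pseudodifferential operator of order $q$ lowers the index of either norm by $q$, because its commutator with $\gamma_j$ has order $q-1$. Adding $r$ times a uniformly smooth function to one of $\gamma_1,\dots,\gamma_6$ gives equivalent norms. In particular, the norms at consecutive time levels are equivalent.

Let $X_\rho=X+4\rho\nu$ and $\Gamma_\rho=X_\rho(\Sigma)$. The next two lemmas are proved in Appendix B.

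\begin{lem}\label{norms}
\textup{(a)} On $\Omega$ we have $\|f\|_{[k]}\simeq\sum_{j\le k}\|\gamma\nabla^jf\|$ for $k=0,1,2$, and
\[
\|f\|_{(0)}\simeq\|f/\gamma\|,\qquad\|\gamma f\|_{H^1}+\|f\|_{W^{1,1}}+\|f\circ X\|_{[1/2]}+\|f\circ X_\rho\|_{[1/2]}\le C\|f\|_{[1]} .
\]
\textup{(b)} On $\Sigma$ we have $\|\gamma\psi\|_{L^4}\le C\|\psi\|_{[1/2]}$ and $\langle|f|,|\psi|\rangle\le C\|f\|_{(0)}\|\psi\|_{[1/2]}$.

\noindent\textup{(c)} The operators $D_iD_j\Delta_h^{-1}$ are uniformly bounded in $\|\cdot\|_{1/\omega}$.
\end{lem}

For $\zeta\in H^1(\Omega)^3$ put $\tn\zeta=\|\zeta\|_{[1]}+\|\gamma\nabla^2\zeta\|_{L^2(\Omega\setminus\Gamma_\rho)}$. Let $\mathbb P$ be the Leray projection. The Stokes single layer potential on $\Gamma_\rho$ and its trace are
\[
S\psi=\mathbb P(-\Delta)^{-1}\int_\Sigma\psi(s)\,\delta(\cdot-X_\rho(s))\,ds,\qquad\cS\psi=(S\psi)\circ X_\rho ,
\]
where inverse Laplacians annihilate constants. We use two classical facts \cite{HW}. The operator $S$ maps $H^{1/2}(\Sigma)$ boundedly into $H^2$ on each side of $\Gamma_\rho$. The operator $\cS$ is a self-adjoint pseudodifferential operator of order $-1$ with positive definite principal symbol. Near its singularity the periodic kernel differs from the Stokeslet by a smooth function, so both facts hold on $\Omega$. They hold uniformly, since the surfaces depend smoothly on $(t,\rho)$ in a compact set.

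\begin{lem}\label{layer}
We have $\tn{S\psi}\le C\|\psi\|_{[1/2]}$ and $\|S\psi\|_{[1]}+\|\partial_tS\psi\|_{[0]}\le C\|\psi\|_{[-1/2]}$.
\end{lem}

Define the positive elliptic operator $\cL$ by $\langle\cL f,\psi\rangle=\langle\mathbb H\nabla_\Sigma f,\nabla_\Sigma\psi\rangle+\langle f,\psi\rangle$.

\begin{lem}[Stability]\label{stab}
Let $(\cB,a,q)$ be either $(-\mu\Delta,-1,1)$ on $\Omega$ or $(\mu^{-1}\cS\cL,0,\frac12)$ on $\Sigma$. Suppose that $d_tf^n+\cB^nf^n=R_1^n+R_2^n$ for $l<n\le l'$. With maxima and sums over this range,
\[
\max\|f^n\|_{(a)}^2+\sum\Delta t\|f^n\|_{(a+q)}^2\le C\|f^l\|_{(a)}^2+C\sum\Delta t\|R_1^n\|_{(a-q)}^2+C\Big(\sum\Delta t\|R_2^n\|_{(a)}\Big)^2 .
\]
\end{lem}
\begin{proof}
We first prove the estimate with ordinary Sobolev norms and any fixed real $a$. For $-\mu\Delta$ it is the usual energy estimate. On $\Sigma$ let $J=(1-\Delta_\Sigma)^{(a-1)/2}$, and give $H^a$ the inner product $\langle\cL Jf,Jf'\rangle$, which is smooth in $t$. Since $J$ is scalar, $[J,\cS\cL]$ has order $a-1$. G{\aa}rding's inequality \cite{Tay} for $\cS$ gives
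\[
\langle\cL J\cS\cL f,Jf\rangle\ge\langle\cS\cL Jf,\cL Jf\rangle-C\|f\|_{H^a}^2\ge c\|f\|_{H^{a+1/2}}^2-C\|f\|_{H^a}^2 .
\]
Hence each step is uniquely solvable. Testing with $f^n$ and applying Gronwall's inequality gives the unweighted estimate.

Now decompose $R_1^n$, $R_2^n$ and $f^l$ as in the definition of the weighted norms, using the functions $\gamma_j^{l+1}$ for $f^l$. Let $f_j$ solve the problem whose data are the $j$th components. Then $f_*=f-\sum_j\gamma_jf_j$ solves the problem with the starred components and the additional source
\[
-\sum_j\big([\cB^n,\gamma_j^n]f_j^n+(d_t\gamma_j^n)f_j^{n-1}\big).
\]
The last term is absent for $n=l+1$. As $q\ge\frac12$, this source is bounded in $l^2(H^{a+1-q})$ by the norms of the $f_j$ in $l^2(H^{a+q})$. We apply the unweighted estimate to $f_j$ with index $a$ and to $f_*$ with index $a+1$.
\end{proof}

\section{Error Analysis for the Discrete Scheme}
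In this section we prove \eqref{intro} by induction. Put $e^n=X_h^n-\pi X^n$ and $e^{-1}=0$, and write $\nabla e$ for $\nabla_\Sigma e$. Fix $1\le m\le N$ and assume that for $0\le n<m$
\begin{equation}\label{H}
\begin{gathered}
\|e^n\|_{L^\infty}\le\rho,\qquad\sup_s\int_{|s'-s|\le r_n}|\nabla e^n|^2\,ds'\le Khr_n^2,\\
\|W^n-\cI^*u^n\|\le h^{3/8},\qquad\|W^n\|_{1,h}\le h^{-1/8}.
\end{gathered}
\end{equation}
At all levels $n\le m$ we form the weights with $r=r_m$ and one arbitrary point $s_0$. Covering by discs of radius $r_n$ gives, for $n<m$,
\begin{equation}\label{morrey}
\int_{|s'-s|\le\ell}|\nabla e^n|^2\,ds'\le CKh(r_n^2+\ell^2),\qquad\|\nabla e^n/\gamma\|^2\le CKh|\log h|\le\Lambda^{1/2}h .
\end{equation}
In the discussion of step $n\le m$, \emph{the unmarked symbols $e$ and $X_h$ refer to level $n-1$, and all other unmarked symbols refer to level $n$.} The triangle containing $s$ is $\tau$. Note that $X_h(\tau)\subset B(X(s),2\rho)$.

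\subsection{Consistency Analysis}
The gradient of $u$ jumps across $\Gamma$ by $\mathbf j\otimes\nu$, and $\mathbf j\cdot\nu=0$ by incompressibility. Let $\Psi$ be a smooth field that equals $\frac12\mathbf j\times\nu$ on $\Gamma$, and split
\[
u=\ur+z,\qquad z=\nabla\times(\Psi b_+^2).
\]
Then $\nabla z$ has the same jump as $\nabla u$. Hence $\ur$ is bounded in $W^{2,\infty}$, is divergence free, and equals $u$ on $\Gamma$.

We now move the kink. Let $\mathcal M$ be a smooth average on $\Sigma$ over discs of radius $\eta$. Its kernel is nonnegative, has mass one, and has $j$th derivatives $O(\eta^{-2-j})$. Let $o_e(s)$ be the oscillation of $e$ on the disc of radius $2\eta$ about $s$, and put
\[
\epsilon=K_0(h+\mathcal Mo_e),\qquad\hat e(s)=h+\max_{|s'-s|\le4\eta}|e(s')| .
\]
The constant $K_0$ is fixed in Lemma \ref{aux} and does not depend on $K$. The inverse inequality and \eqref{morrey} give
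\begin{equation}\label{oe}
\|o_e/\gamma\|\le C\eta^2h^{-1}\|\nabla e/\gamma\|\le C\Lambda^{1/4}h^{5/4}.
\end{equation}
The same bound holds for the oscillation on discs of radius $4\eta$. By Lemma \ref{norms}(b),
\begin{equation}\label{ehat}
\langle\hat e,|\psi|\rangle\le C(h+\|e\|_{(0)})\|\psi\|_{[1/2]} .
\end{equation}
Take $\Theta\in C_c^\infty(-1,1)$ with $\Theta(0)=1$. In normal coordinates define
\[
\xi(X(s)+b\nu)=\Theta(b/\eta)\,(\mathcal Me+\epsilon\nu)(s),\qquad\Phi={\rm id}+\xi,\qquad Y=\Phi\circ X .
\]
For $j\le2$ we have $|\nabla^j\xi|\le C\rho\eta^{-j}$. This includes time derivatives of the geometry with $e$ frozen. Thus $|\nabla\xi|\le1/10$, and $\Phi$ is a diffeomorphism that equals the identity where $|b|\ge\eta$. The auxiliary function and the velocity error are
\[
b_*=b\circ\Phi^{-1},\quad z_*=\nabla\times(\Psi(b_*)_+^2),\quad u_*=\ur+z_*,\quad V^n=\cI^*u_*,\quad\theta^n=W^n-V^n\in V_h .
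\]
They are defined for $0\le n\le m$. Let $U=\{|b|\le2\eta\}$.

\begin{lem}\label{aux}
The field $u_*$ is uniformly Lipschitz. We have $|u_*-u|\le C\hat e(s)$ on $B(X(s),5\rho)$, and
\begin{equation}\label{ustar}
|u_*-u|\le C\rho\,\one_{\{|b|\le\eta\}},\qquad|\nabla z_*-(\nabla z)\circ\Phi^{-1}|\le C\frac\rho\eta\,\one_{\{|b|\le\eta\}} .
\end{equation}
If $K_0$ is large enough, then for $n\ge1$
\begin{equation}\label{kin}
d_te^n=\pi(\cJ\theta\circ X_h)+R,\qquad|R|\le C\hat e,\qquad|\nabla_\tau R|\le C(\rho+|\nabla e|).
\end{equation}
\end{lem}
\begin{proof}
For $j\le2$ we have $|\nabla^j(b_*-b)|\le C\rho\eta^{-j}$. On $B(X(s),5\rho)$ the factor $\rho$ may be replaced by $\hat e(s)$. The formula $z_*=2(b_*)_+\nabla b_*\times\Psi+(b_*)_+^2\nabla\times\Psi$ gives
\[
|z_*-z|\le C(|b_*-b|+\eta|\nabla(b_*-b)|).
\]
It also shows that, where $|b|\le\eta$, both $\nabla z_*$ and $(\nabla z)\circ\Phi^{-1}$ equal $2\cdot\one_{\{b_*>0\}}(\nabla b\times\Psi)\otimes\nabla b+O(\rho/\eta)$. This proves the bounds on $u_*$.

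The ball $B(X-\epsilon\nu,\epsilon)$ lies in $\Omega^-$. Since $|\nabla\xi|\le1/10$, its image under $\Phi$ contains $B(Y-\epsilon\nu,\epsilon/2)$. Hence $u_*=\ur$ on the latter ball, whose centre is $X+\mathcal Me$. Every point of $X_h(\tau)$ lies within $Ch+\mathcal Mo_e(s)$ of this centre. We fix $K_0$ so large that the ball contains the stencils of $\cJ\cI^*$ at all points of $X_h(\tau)$. Then
\[
R=\pi\big((\cJ\cI^*\ur)\circ X_h-d_tX^n\big).
\]
Now $\|\cJ\cI^*\ur-\ur\|_{W^{1,\infty}}\le Ch$, and $d_tX^n=\ur\circ X+O(\Delta t)$ in $C^1(\Sigma)$. This bounds $R$. On $X_h(\tau)$ the gradient of $\cJ\cI^*\ur$ is $\nabla\ur(X(s))+O(\rho)$. Since $\nabla_\tau X_h=\nabla_\Sigma X+O(h+|\nabla e|)$, the bound on $\nabla_\tau R$ follows from \eqref{tri}.
\end{proof}

We measure the dissipation by
\[
\cD_n=\|\nabla_h\theta^n\|_\omega+r^{-1}\|\theta^n\|_\omega,\qquad\text{so that}\qquad\|\omega^{1/2}\theta^n\|_{1,h}\le C\cD_n .
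\]
Lemma \ref{aux} gives $\cD_0\le C$ and $\|\theta^0\|_\omega\le C\rho$. By \eqref{H}, \eqref{sob} and interpolation,
\begin{equation}\label{l3}
\|\theta^n\|_{l^3}\le Ch^{1/8},\qquad\|W^n\|_{l^4}\le C,\qquad\|W^n\|_{l^\infty}\le Ch^{-5/8}\qquad(n<m).
\end{equation}
Put $\sigma_e=\sigma_h[X_h]-\sigma_h[X^{n-1}]$. By (A2) and \eqref{tri},
\begin{equation}\label{sige}
|\sigma_e|\le C|\nabla e|,\qquad|\sigma_e-\mathbb H\nabla e|\le C(h+|\nabla e|)|\nabla e| .
\end{equation}
Also $\sigma_h[X^{n-1}]=\sigma(s,\nabla_\Sigma X)+O(h)$. Hence \eqref{tri} gives, for any nodal values $f$ and any function $f'$,
\begin{equation}\label{force}
|\langle\sigma_h[X^{n-1}],\nabla_\tau f\rangle+\langle F,f'\rangle|\le C\int_\Sigma\max_{s_k\in\tau}|f(s_k)-f'(s)|\,ds .
\end{equation}

Next we need trace estimates on the computed membrane, which is not known to be embedded. Let $w$ be any of the weights $1$, $\gamma^{\pm2}$, $\omega^{\pm1}$. For $f\in H^1(\Omega)$ let $\bar f(s)$ be the mean of $f$ over $B(X(s),4\rho)$. The maps $X$, $X_\rho$, $Y$ are uniformly bi-Lipschitz and lie within $C\rho$ of each other. The trace and Poincar\'e inequalities on balls of radius $C\rho$ therefore give
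\begin{equation}\label{trace}
\|f\circ X-\bar f\|_w+\|f\circ X_\rho-\bar f\|_w+\|f\circ Y-\bar f\|_w\le C\rho^{1/2}\|\nabla f\|_w .
\end{equation}
For a grid function $f$ we write $\bar f$ for $\overline{\cJ_0f}$. With $y$ ranging over grid points, put
\[
f^\sharp(s)=\max_{|y-X(s)|\le3\rho}|f(y)|,\qquad\osc f(s)=\max_{{\rm dist}(y,X_h(\tau))\le Ch}|f(y)-\bar f(s)|,
\]
where $Ch$ is the radius of the stencils. Finally, put $\gap v(s)=\max_{s_k\in\tau}|\cJ v(X_h(s_k))-\cR v(Y(s))|$.

\begin{lem}\label{mem}
For grid functions $v,f$ and a matrix field $\chi\in H^1(\Omega)$,
\begin{gather}
\|\nabla_\tau(\cJ v\circ X_h)\|_w\le C\Lambda^2h^{-1/2}\|\nabla_hv\|_w,\label{inv}\\
\langle\gap v,1\rangle\le Ch^{1/2}\|\nabla_hv\|_{1/\omega},\qquad\langle\gap v,|\psi|\rangle\le Ch^{1/2}\|\nabla_hv/\gamma\|\,\|\psi\|_{[1/2]},\label{gap}\\
|\langle\sigma_e,\bar\chi\nabla_\tau X_h\rangle-\langle\mathbb H\nabla e,(\chi\circ X)\nabla_\Sigma X\rangle|\le C\Lambda^{1/4}(h\rho)^{1/2}\|\chi\|_{[1]},\label{lin}\\
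\|f^\sharp\|\le C\|f\|_{1,h},\qquad\big\||\nabla e|f^\sharp\big\|\le CK^{1/2}r_{n-1}\|f\|_{1,h},\label{sharp}\\
\|(1+|\nabla e|)\osc f\|_w\le CK^{1/2}r_{n-1}\|\nabla_hf\|_w .\label{osc}
\end{gather}
\end{lem}
\begin{proof}
By \eqref{morrey} and \eqref{rel}, a disc of radius $C\rho$ has mass at most $C\rho^2$ for the measure $(1+|\nabla e|^2)\,ds$. We also have
\[
|\nabla_\tau(\cJ v\circ X_h)|\le C(1+|\nabla e|)\,h^{-3/2}\|\nabla_hv\|_{l^2(B(X(s),3\rho))}.
\]
Fubini's theorem now gives \eqref{inv}.

If $\epsilon(s)\le\ell$, the proof of Lemma \ref{aux} shows that
\[
\gap v\le G_\ell:=C\ell h^{-3/2}\|\nabla_hv\|_{l^2(B(Y(s),2\ell))},\qquad\|G_\ell\|_w\le C\ell^2h^{-3/2}\|\nabla_hv\|_w .
\]
We take $\ell=3K_0\rho$ on $\Sigma'=\{\mathcal Mo_e>h\}$ and $\ell=2K_0h$ elsewhere. The first choice loses a factor $\Lambda^4$. By \eqref{oe}, $\int_{\Sigma'}\gamma^{-2}\le C\Lambda^{1/2}h^{1/2}$. Since $\kappa\le1/40$, it follows that
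\[
\|\one_{\Sigma'}\|_\omega\le C\Lambda^{-4},\qquad\|\one_{\Sigma'}\gamma\psi\|\le|\Sigma'|^{1/4}\|\gamma\psi\|_{L^4}\le C\Lambda^{-4}\|\psi\|_{[1/2]} .
\]
The Cauchy--Schwarz inequality gives \eqref{gap}.

The remaining bounds use a dyadic chain. Write $f_B$ for the mean over $B$. Poincar\'e's inequality gives
\begin{equation}\label{chain}
|f_{B(y,\ell)}-f_{B(y,2\ell)}|^2\le C\ell^{-1}\|\nabla f\|_{L^2(B(y,2\ell))}^2 .
\end{equation}
Let $y=y(s)$, and suppose that a measure on $\Sigma$ gives mass at most $M(\ell)$ to the preimage of every ball of radius $C\ell$. By Fubini's theorem, the integral of \eqref{chain} is then at most $CM(\ell)\ell^{-1}\|\nabla f\|^2$.

Take $y=X$ and the measure $|\nabla e|^2ds$. Summing the square roots over dyadic $\ell\ge4\rho$ and using \eqref{morrey}, we get
\begin{equation}\label{barf}
\big\||\nabla e|\bar f\big\|^2\le CKh(r_{n-1}^2/\rho+1)\|f\|_{H^1}^2\le C\rho\|f\|_{H^1}^2 .
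\end{equation}
By \eqref{sige}, the left side of \eqref{lin} is at most
\[
C\|\nabla e/\gamma\|\big(\|(h+|\nabla e|)\gamma\bar\chi\|+\|\gamma(\bar\chi-\chi\circ X)\|\big).
\]
Now \eqref{lin} follows from \eqref{morrey}, \eqref{trace}, and \eqref{barf} with $f=\gamma|\chi|$.

For a grid function the chain starts at $\ell=h$, because $|f(y)-(\cJ_0f)_{B(y,h)}|\le Ch|\nabla_hf|$. Summing \eqref{chain} pointwise up to $\ell\simeq\rho$ gives
\[
f^\sharp(s)\le|\bar f(s)|+Ch^{-1/2}\|\nabla_hf\|_{l^2(B(X(s),5\rho))}.
\]
With \eqref{trace}, \eqref{morrey} and \eqref{barf} this proves \eqref{sharp}.

For \eqref{osc}, let $y(s)$ attain the maximum in $\osc f(s)$, and take the measure $(1+|\nabla e|^2)\,ds$. We claim that
\begin{equation}\label{mass}
M(\ell)\le C(\ell^2+Khr_{n-1}^2),\qquad h\le\ell\le C\rho .
\end{equation}
The preimage of a ball of radius $C\ell$ lies in a disc of radius $C\rho$. Let $\mathsf M$ be the Hardy--Littlewood maximal function of $|\nabla e|$ restricted to a fixed enlargement of that disc. For a small constant $c_0$, the maximal inequality and \eqref{morrey} show that $\{\mathsf M>c_0\}$ has area at most $CKhr_{n-1}^2$. For almost all points $s,s'$ of the disc outside this set,
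\[
|e(s)-e(s')|\le Cc_0|s-s'|,\qquad|y(s)-X(s)-e(s)|\le Ch .
\]
Hence $|s-s'|\le C(|y(s)-y(s')|+h)$, and these points contribute an area of at most $C\ell^2$. The mass of $|\nabla e|^2$ is bounded by \eqref{morrey}, so \eqref{mass} holds. The weight $w$ is essentially constant on all balls of the chain. Finally,
\[
\sum_{\ell\text{ dyadic},\ h\le\ell\le C\rho}\big(\ell+Khr_{n-1}^2/\ell\big)^{1/2}\le C(\rho+Kr_{n-1}^2)^{1/2}\le CK^{1/2}r_{n-1},
\]
which gives \eqref{osc}.
\end{proof}

The main consistency result is proved in Appendix A.

\begin{lem}[Consistency]\label{cons}
For $1\le n\le m$ and $v\in V_h$,
\begin{multline}\label{err}
\big|(d_t\theta^n+N_h(W^{n-1})-N_h(V^{n-1}),v)_h+\mu(\nabla_h\theta^n,\nabla_hv)_h+\langle\sigma_e,\nabla_\tau(\cJ v\circ X_h)\rangle\big|\\
\le Ch^{1/2}\big(\|v\|_{1/\omega}+\|\nabla_hv\|_{1/\omega}\big).
\end{multline}
\end{lem}

\subsection{Error Estimates in Weak Norms}
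We show that the error in weak norms is smaller than the energy error by almost a factor $h^{1/2}$.

\begin{prop}\label{low}
Under \eqref{H}, for every $l\le m$,
\[
\max_{n\le l}\|e^n\|_{(0)}^2+\sum_{n=1}^l\Delta t\big(\|e^n\|_{(1/2)}^2+\|\theta^n/\gamma\|^2\big)\le C\Lambda^{1/2}\rho\Big(h+\sum_{n=1}^l\Delta t\,\cD_n^2\Big).
\]
\end{prop}
\begin{proof}
Let $\mathsf m_\rho$ be a standard even mollifier supported in $B(0,\rho)$, and set
\[
E^n=\mathbb P\,\mathsf m_\rho*(\cI W^n-u^n),\quad\tilde E^n=\mathsf m_\rho*(\cR W^n-u^n),\quad\beta_n=\Lambda^{1/4}\rho^{1/2}(h^{1/2}+\cD_n+\cD_{n-1}).
\]
By Lemma \ref{rec}, $\tilde E^n$ is divergence free. Constant test functions in \eqref{model} and \eqref{weak} show that its mean is $O(\Delta t)$. We have $\cR W-u=\cR\theta+O(h+\rho\one_U)$. By \eqref{wt}, $\|(h+\rho\one_U)/\gamma\|\le Ch$ and $\|\nabla_h\theta^n/\gamma\|\le C\Lambda^{1/4}\cD_n$. Therefore
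\begin{equation}\label{EE}
\|E^j-\tilde E^j\|_{(0)}\le C\beta_n,\qquad\|\theta^j/\gamma\|\le C(\|E^j\|_{(0)}+\beta_n),\qquad j=n-1,n .
\end{equation}

\emph{Step 1: the momentum equation.} We claim that for every divergence-free $\zeta$ with $\tn\zeta<\infty$,
\begin{equation}\label{mom}
\big|(d_tE^n,\zeta)+\mu(\nabla\tilde E^n,\nabla\zeta)+\langle\cL e^n,\zeta\circ X_\rho\rangle\big|\le C\beta_n'\tn\zeta+C\|E^{n-1}\|_{(0)}\|\zeta\|_{[1]},
\end{equation}
where $\beta_n'=\beta_n+\|e^{n-1}\|_{(0)}+\|e^n\|_{(0)}+h^{1/8}\|E^{n-1}\|_{(0)}$.

Higher order reflection across $\Gamma_\rho$ extends the inner and outer parts of $\zeta$ to fields $\zeta^-$ and $\zeta^+$ on $\Omega$. They satisfy $\|\zeta^\pm\|_{[2]}\le C\tn\zeta$, because $\gamma$ is comparable at reflected points. Let $\phi=\mathsf m_\rho*\zeta$. The Hessian of $\zeta$ consists of a piecewise part and the jump of $\nabla\zeta$ on $\Gamma_\rho$. Hence Lemma \ref{norms} gives
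\begin{equation}\label{phi}
\|\phi\|_{W^{2,1}}+\|\gamma\nabla\phi\|_{L^6}+\rho^{1/2}\|\gamma\nabla^2\phi\|\le C\tn\zeta .
\end{equation}
We test \eqref{weak} with $\cI^*\phi$, test \eqref{model} at $t^n$ with $\phi$, and subtract.

The time derivatives and body forces give $(d_tE^n,\zeta)+O(h\|\phi\|_{W^{1,1}})$. Here we use
\begin{equation}\label{dtu}
|d_tu^n-u_t^n|\le C(h+\one_{\{|b|\le Ch\}}).
\end{equation}
By Lemma \ref{rec}(b), the difference of $(\nabla_hW,\nabla_h\cI^*\phi)_h$ and $(\nabla\cR W,\nabla\phi)$ pairs $\nabla_hW$ with a difference of two local means of $\nabla\phi$. The viscous terms thus give $\mu(\nabla\tilde E^n,\nabla\zeta)$ with an error of at most
\[
Ch\int_\Omega(1+|\nabla_h\theta|)|\nabla^2\phi|\le C\beta_n\tn\zeta .
\]
In the same way, after summation by parts, the convection terms differ by at most
\[
Ch\|\phi\|_{W^{2,1}}+C\int_\Omega(\rho\one_U+|\theta^{n-1}|+|\theta^{n-1}|^2)|\nabla\phi| .
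\]
The quadratic part is at most $C\|\theta^{n-1}\|_{l^3}\|\theta^{n-1}/\gamma\|\,\|\gamma\nabla\phi\|_{L^6}$. By \eqref{l3}, \eqref{EE} and \eqref{phi}, these errors are bounded by the right side of \eqref{mom}.

For the elastic terms put $\chi=\nabla\zeta^-$ and $\tilde\phi=\cJ\cI^*\phi$. On $B(X(s),3\rho)$ we have $\phi=\mathsf m_\rho*\zeta^-$. So Poincar\'e's inequality gives, on $B(X(s),2\rho)$,
\[
|\nabla\tilde\phi-\bar\chi(s)|+h^{-1}|\tilde\phi-\phi|\le Q(s):=C\rho^{-1/2}\|\nabla\chi\|_{L^2(B(X(s),4\rho))} .
\]
As in the proof of \eqref{inv}, $\|\gamma(1+|\nabla e|)Q\|\le C\rho^{1/2}\tn\zeta$. Moreover,
\[
\nabla_\tau(\tilde\phi\circ X_h)=\bar\chi\nabla_\tau X_h+O\big((1+|\nabla e|)Q\big).
\]
Now \eqref{lin}, \eqref{trace} and \eqref{morrey} yield
\[
\langle\sigma_e,\nabla_\tau(\tilde\phi\circ X_h)\rangle=\langle\mathbb H\nabla e,\nabla_\Sigma(\zeta\circ X_\rho)\rangle+O(\beta_n\tn\zeta).
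\]
We may replace $e$ by $e^n$ on the right, since $\Delta t\|\nabla d_te^n/\gamma\|\le C\beta_n$ by \eqref{kin} and \eqref{inv}. The zeroth order term of $\cL$ is at most $C\|e^n\|_{(0)}\tn\zeta$. Finally, \eqref{force}, \eqref{trace}, \eqref{ehat} and $\hat e\le2\rho$ give
\begin{align*}
|\langle\sigma_h[X^{n-1}],\nabla_\tau(\tilde\phi\circ X_h)\rangle+\langle F,\phi\circ X\rangle|&\le C\langle\hat e,|\bar\chi|+Q\rangle\\
&\le C\langle\hat e,|\chi\circ X|\rangle+C\Lambda^{1/4}\rho^{3/2}\tn\zeta\le C\beta_n'\tn\zeta .
\end{align*}
This proves \eqref{mom}.

\emph{Step 2: the motion of the markers.} By Lemma \ref{aux}, $\tilde E^n\circ X_\rho=(\mathsf m_\rho*\cR\theta)\circ X_\rho+O(\hat e)$. By \eqref{trace} and Poincar\'e's inequality,
\[
\big\|\big((\mathsf m_\rho*\cR\theta)\circ X_\rho-\cR\theta\circ Y\big)/\gamma\big\|\le C\rho^{1/2}\|\nabla_h\theta/\gamma\|\le C\beta_n .
\]
By \eqref{kin}, $|\cR\theta\circ Y-d_te^n|\le\gap\theta+C\hat e$. Hence \eqref{gap} and \eqref{ehat} give
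\begin{equation}\label{kin2}
\|\tilde E^n\circ X_\rho-d_te^n\|_{(-1/2)}\le C\beta_n' .
\end{equation}

\emph{Step 3: two parabolic equations.} Define the corrected position error $f^n=e^n+\mu^{-1}(S^n)^*E^n$. By Lemma \ref{layer},
\begin{equation}\label{fe}
\|f^n-e^n\|_{(1/2)}\le C\|E^n\|_{(-1)} .
\end{equation}
Take $\zeta=S^n\psi$ in \eqref{mom}. Since $\tilde E^n$ is divergence free,
\[
(\nabla\tilde E^n,\nabla S^n\psi)=\Big\langle\tilde E^n\circ X_\rho-\int_\Omega\tilde E^n,\psi\Big\rangle .
\]
Also $(d_tE^n,S^n\psi)=\mu\langle d_t(f-e)^n,\psi\rangle-(E^{n-1},(d_tS^n)\psi)$. Using \eqref{kin2}, \eqref{fe} and Lemma \ref{layer}, we obtain $d_tf^n+\mu^{-1}\cS\cL f^n=R_1^n+R_2^n$ with
\[
\|R_1^n\|_{(-1/2)}\le C(\beta_n'+\|E^n\|_{(-1)}),\qquad\|R_2^n\|_{(0)}\le C\|E^{n-1}\|_{(0)} .
\]
Next let $\zeta$ be the Leray projection of an arbitrary $H^2$ field. Lemma \ref{norms} gives $|\langle\cL e^n,\zeta\circ X_\rho\rangle|\le C\|e^n\|_{(1/2)}\|\zeta\|_{[2]}$. By \eqref{EE} and \eqref{fe}, we obtain $d_tE^n-\mu\Delta E^n=R_3^n+R_4^n$ with
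\[
\|R_3^n\|_{(-2)}\le C(\beta_n'+\|f^n\|_{(1/2)}+\|E^n\|_{(-1)}),\qquad\|R_4^n\|_{(-1)}\le C\|E^{n-1}\|_{(0)} .
\]

\emph{Step 4: conclusion.} With maxima and sums over $0\le n\le l$, put
\[
\cZ_1(l)=\max\|f^n\|_{(0)}^2+\sum\Delta t\|f^n\|_{(1/2)}^2,\qquad\cZ_2(l)=\max\|E^n\|_{(-1)}^2+\sum\Delta t\|E^n\|_{(0)}^2 .
\]
Let $\cZ=\cZ_1+\cZ_2$ and $\mathsf b(l)=\sum_{n=1}^l\Delta t\,\beta_n^2$. If $0<t^{l'}-t^l\le T_0$, Lemma \ref{stab} gives
\begin{align*}
\cZ_1(l')&\le C(\cZ(l)+\mathsf b(l'))+C(T_0+h^{1/4})\cZ(l'),\\
\cZ_2(l')&\le C(\cZ(l)+\mathsf b(l')+\cZ_1(l'))+C(T_0+h^{1/4})\cZ(l').
\end{align*}
We insert the first inequality into the second and fix $T_0$ small. This gives $\cZ(l')\le C(\cZ(l)+\mathsf b(l'))$. Since $\cZ(0)\le Ch^2$, a bounded number of such steps gives $\cZ(l)\le C(h^2+\mathsf b(l))$. The proposition follows from \eqref{fe} and \eqref{EE}.
\end{proof}

\subsection{Localized Energy Estimate}
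\begin{prop}\label{energy}
Under \eqref{H}, with $C$ independent of $K$, $m$ and $s_0$,
\[
\|\theta^m\|_\omega^2+\|\nabla e^m\|_\omega^2+\sum_{n=1}^m\Delta t\,\cD_n^2\le Ch .
\]
\end{prop}
\begin{proof}
\emph{Step 1: the test function.} In \eqref{err} take
\[
v=\omega\theta+v',\qquad v'=-\nabla_h\Delta_h^{-1}q,\qquad q=\nabla_h\cdot(\omega\theta).
\]
Since $\nabla_h\cdot\theta=0$, we have $|q|\le Cr^{-1}\omega|\theta|$ and $|\nabla_hq|\le Cr^{-1}\omega(|\nabla_h\theta|+r^{-1}|\theta|)$. Define the grid fields $\chi^1=\theta\otimes\nabla\omega$ and $\chi^2=\nabla_hv'$. Lemma \ref{norms}(c) gives
\begin{equation}\label{vchi}
\|v\|_{1/\omega}+\|\nabla_hv\|_{1/\omega}+\|\chi^i\|_{1/\omega}+r\|\nabla_h\chi^i\|_{1/\omega}\le C\cD_n,\qquad i=1,2 .
\end{equation}
The field $v'$ is orthogonal to $d_t\theta^n$ and to $\Delta_h\theta^n$. Also $|d_t\omega|\le C\omega/r$. Therefore
\[
(d_t\theta^n,v)_h+\mu(\nabla_h\theta^n,\nabla_hv)_h\ge\tfrac12d_t\|\theta^n\|_\omega^2+c\cD_n^2-Cr^{-2}\|\theta^n\|_\omega^2-Cr\cD_{n-1}^2 .
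\]
By \eqref{sob} and \eqref{l3}, the convection term is at most
\[
C\big(\|\theta^{n-1}\|_\omega+\|\theta^{n-1}\|_{l^3}\|\omega^{1/2}\theta^{n-1}\|_{l^6}\big)\cD_n\le C(r+h^{1/8})\cD_{n-1}\cD_n .
\]
The right side of \eqref{err} is at most $Ch^{1/2}\cD_n$.

\emph{Step 2: the relative energy.} On each triangle we evaluate the weight at the computed position $x_\tau=X_h(s_\tau)$. Put
\[
\varpi^n=\omega(x_\tau,t^n),\qquad\cH^n=\int_\Sigma\varpi^n\,\cE(s_\tau;\nabla_\tau X_h^n|\nabla_\tau X^n)\,a_h\,ds,\qquad\alpha_n=1+Kr_{n-1}^2/r^2,
\]
and $\cH^0=0$. By (A2), $\cH^n\simeq\|\nabla e^n\|_\omega^2$.

The function $\cE(s;B+A|B)$ has $A$-gradient $\sigma(s,B+A)-\sigma(s,B)$ and bounded $A$-Hessian. For bounded $B$, its $B$-gradient is $O(|A|^2)$. Hence
\[
d_t\cH^n\le\langle\varpi^n\sigma_e,\nabla_\tau d_te^n\rangle+C\cH^{n-1}+C\Delta t\|\nabla d_te^n\|_\omega^2+C\langle|d_t\varpi^n|,|\nabla e|^2\rangle,
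\]
where the last term is absent for $n=1$. By \eqref{kin}, \eqref{inv} and $\Delta t\le\Lambda^{-5}h$,
\[
\Delta t\|\nabla d_te^n\|_\omega^2\le C\Lambda^{-1}\cD_n^2+C(h+\cH^{n-1}).
\]
The weight $\varpi^n$ is a fixed function of $X_h^{n-1}(s_\tau)-X^n(s_0)$. The difference quotient of this vector is $d_te^{n-1}(s_\tau)+O(\gamma)$. So \eqref{kin} gives $|d_t\varpi^n|\le C\omega(1+r^{-1}(\theta^{n-1})^\sharp)$. We apply \eqref{sharp} to $\omega^{1/2}\theta^{n-1}$ and use \eqref{kin} once more, to obtain
\begin{equation}\label{dH}
d_t\cH^n\le\langle\varpi^n\sigma_e,\nabla_\tau(\cJ\theta\circ X_h)\rangle+C(h+\cH^{n-1})+C\Lambda^{-1}\cD_n^2+C(\alpha_n\cH^{n-1})^{1/2}\cD_{n-1} .
\end{equation}

\emph{Step 3: the elastic flux.} For a fixed triangle write $v=\varpi^n\theta+(\omega-\varpi^n)\theta+v'$. Let $y$ be a grid point within $Ch$ of $X_h(\tau)$. Then $|y-x_\tau|$ is bounded both by $Ch(1+|\nabla e|)$ and by $C\rho\le Cr^2$. Taylor's formula gives
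\[
(\omega(y)-\varpi^n)\theta(y)=\bar\chi^1(y-x_\tau)+O\big(h(1+|\nabla e|)(\osc\chi^1+\omega\theta^\sharp)\big).
\]
The operator $\cJ$ is exact on affine functions. On $X_h(\tau)$ we have $\nabla\cJ v'=\bar\chi^2+O(\osc\chi^2)$. Hence by \eqref{tri}
\begin{multline*}
\nabla_\tau(\cJ v\circ X_h)=\varpi^n\nabla_\tau(\cJ\theta\circ X_h)+(\bar\chi^1+\bar\chi^2)\nabla_\tau X_h\\
+O\big((1+|\nabla e|)(\osc\chi^1+\osc\chi^2+\omega\theta^\sharp)\big).
\end{multline*}
We pair this identity with $\sigma_e$. The first term is the one in \eqref{dH}. By \eqref{sharp}, \eqref{osc} and \eqref{vchi}, the remainder contributes at most $C(\alpha_n\cH^{n-1})^{1/2}\cD_n$.

For the middle term put $\chi=\cJ_0\chi^1+\cJ_0\chi^2$. Since $\gamma^2\le1/\omega$, \eqref{vchi} gives $\|\chi\|_{[1]}\le C\cD_n/r$. By \eqref{lin}, Lemma \ref{norms}(a) and \eqref{rel}, this term contributes at most
\[
C\big(\|e\|_{(1/2)}+\Lambda^{1/4}(h\rho)^{1/2}\big)\cD_n/r\le C\big(r^{-1}\|e\|_{(1/2)}+h^{1/2}\big)\cD_n .
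\]

\emph{Step 4: conclusion.} Collecting the estimates and using Young's inequality, we find
\[
d_t\big(\tfrac12\|\theta^n\|_\omega^2+\cH^n\big)+c\cD_n^2\le\tfrac c2\cD_{n-1}^2+Ch+C\alpha_n\cH^{n-1}+Cr^{-2}\big(\|\theta^n/\gamma\|^2+\|e^{n-1}\|_{(1/2)}^2\big).
\]
Multiply by $\Delta t$ and sum up to $l\le m$. By Proposition \ref{low} and $r^2\ge\Lambda\rho$, the last term contributes at most $C\Lambda^{-1/2}(h+\sum_{n=1}^l\Delta t\,\cD_n^2)$. Absorbing the sum, we are left with
\[
\|\theta^l\|_\omega^2+\cH^l+\sum_{n=1}^l\Delta t\,\cD_n^2\le Ch+C\sum_{n=1}^l\Delta t\,\alpha_n\cH^{n-1}.
\]
The growth of the radii now removes the dependence on $K$:
\[
\sum_{n=1}^m\Delta t\,\alpha_n\le T+K\int_0^{t^m}\exp(-K(t^m-t))\,dt\le T+1 .
\]
Gronwall's inequality completes the proof.
\end{proof}

\subsection{Error Estimates for the Membrane and the Velocity}
\begin{thm}\label{main}
Assume \textup{(A1)--(A4)}, and let $0<\kappa\le1/40$. There is $h_0>0$ such that for $h\le h_0$ and $\Delta t\le h^{1+5\kappa}$ the solution of \eqref{scheme}, with either $\cJ=\cJ_0$ or $\cJ=\cR$, satisfies
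\[
\max_{0\le n\le N}\max_k|X_k^n-X(s_k,t^n)|\le h^{1-2\kappa},\qquad\Big(\sum_{n=1}^N\Delta t\,\|W^n-u^n\|^2\Big)^{1/2}\le h^{1-2\kappa}.
\]
Here $u^n$ is sampled at the velocity points of the grid.
\end{thm}
\begin{proof}
Hypothesis \eqref{H} holds for $n=0$. We assume it for $n<m$ and verify it for $n=m$.

On the disc of radius $r_m$ about $s_0$ we have $\omega\ge cr_m^{-2}$. Proposition \ref{energy} therefore gives
\[
\int_{|s-s_0|\le r_m}|\nabla e^m|^2\,ds\le C_1hr_m^2,
\]
with $C_1$ independent of $K$, $m$ and $s_0$. We fix $K=\max(1,C_1)$, which gives the second bound in \eqref{H}. By \eqref{wt} and \eqref{ustar}, the same proposition gives $\|W^m-\cI^*u^m\|\le C\Lambda^{1/4}h^{1/2}$. This implies the third bound.

Let $\psi$ be the characteristic function of the disc divided by its area. Then $\|\gamma\psi\|\le C$ and $\|\psi\|_{H^{-1}}\le C|\log h|^{1/2}$. Propositions \ref{low} and \ref{energy} give
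\[
|\langle e^m,\psi\rangle|\le C|\log h|^{1/2}\|e^m\|_{(0)}\le C|\log h|^{1/2}\Lambda^{5/4}h .
\]
The two-dimensional discrete Sobolev inequality on the disc gives
\[
|e^m(s_0)-\langle e^m,\psi\rangle|\le C|\log h|^{1/2}h^{1/2}r_m\le C\exp(KT/2)\,|\log h|^{1/2}\Lambda^{3/2}h .
\]
Both bounds are $o(\rho)$. Since $s_0$ is arbitrary, $\|e^m\|_{L^\infty}\le\rho$.

It remains to bound $\|W^m\|_{1,h}$. Let $n\le m$. By \eqref{l3}, the convection term and the body force in \eqref{weak} are at most $C\|v\|_{1,h}$. By \eqref{force} with $f'=0$, \eqref{morrey}, \eqref{inv} and \eqref{sharp}, the elastic term is at most
\[
C\|v^\sharp\|+C\|\nabla e\|\Lambda^2h^{-1/2}\|\nabla_hv\|\le C\Lambda^3\|v\|_{1,h}.
\]
Let $\Pi_j$ be the projection onto the eigenspaces of $-\Delta_h$ with eigenvalues in $[4^j,4^{j+1})$. Testing \eqref{weak} with $\Pi_jW^n$ gives
\[
(1+\mu4^j\Delta t)\|\Pi_jW^n\|\le\|\Pi_jW^{n-1}\|+C\Delta t\,\Lambda^32^j .
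\]
Hence $2^j\|\Pi_jW^m\|\le C\Lambda^3$. There are $O(|\log h|)$ such blocks, and the mean of $W^m$ is bounded. Thus $\|W^m\|_{1,h}\le C|\log h|\Lambda^3\le h^{-1/8}$.

This closes the induction and proves the estimate for the markers. Finally, $\|W^n-u^n\|\le\|\theta^n\|+Ch$ by \eqref{ustar}. Propositions \ref{low} and \ref{energy} with $m=N$ bound the velocity error by $C\Lambda^{5/4}h\le\rho$.
\end{proof}

\section{Conclusion}
We have proved that the fully discrete IB method for an elastic membrane in a three-dimensional Navier--Stokes fluid converges with every order below one. The estimate holds in the maximum norm for the membrane and in the $l^2(l^2)$ norm for the velocity. It is valid on any interval on which a piecewise smooth solution exists, without smallness of the data, and for any fixed ratio of marker spacing to mesh size.

The existence of that solution is assumed, and the constants depend on the viscosity and on the exact pressure. We have not removed the factor $h^{-2\kappa}$ or reached the time step $\Delta t\simeq h$. Pointwise velocity estimates, pressure estimates, solid walls and elastic laws that violate (A2) are not covered.

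\appendix
\section{Proof of the consistency lemma}
By \eqref{weak}, it suffices to bound
\begin{equation}\label{res}
(d_tV^n+N_h(V^{n-1}),v)_h+\mu(\nabla_hV^n,\nabla_hv)_h+\langle\sigma_h[X^{n-1}],\nabla_\tau(\cJ v\circ X_h)\rangle-(g,\cR v).
\end{equation}
Put
\[
\Upsilon=h+\frac\rho\eta\one_U+\one_{\{|b|\le Ch\}}+\one_{\{|b_*|\le Ch\}} .
\]
Since $\omega\circ\Phi\simeq\omega$, \eqref{wt} and \eqref{rel} give $\|\Upsilon\|_\omega^2\le C(h+\rho^2/\eta)\le Ch$. We write $\approx$ for equality up to $C\int_\Omega\Upsilon(|v|+|\nabla_hv|)$. Such errors are bounded by the right side of \eqref{err}.

\emph{Step 1: the equation for $u_*$.} Let $\tilde v=\cR v$. The function $f_0=u_t+\nabla\cdot(u\otimes u)-\mu\Delta\ur-g$ is bounded. Testing \eqref{model} with $\tilde v\circ\Phi$ gives
\[
(f_0,\tilde v\circ\Phi)+(\mu\nabla z-pI,\nabla(\tilde v\circ\Phi))=\langle F,\tilde v\circ Y\rangle .
\]
We have $\|\tilde v\circ\Phi-\tilde v\|_{L^1}\le C\rho\int_U|\nabla\tilde v|$, so the first term is $\approx(f_0,\tilde v)$. Since $|\nabla\xi|\le C\Upsilon$, we may replace $\nabla(\tilde v\circ\Phi)$ by $(\nabla\tilde v)\circ\Phi$. This matrix has trace zero by Lemma \ref{rec}(a), so the pressure drops out. A change of variables and \eqref{ustar} give $(\nabla z,(\nabla\tilde v)\circ\Phi)\approx(\nabla z_*,\nabla\tilde v)$. Hence
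\begin{equation}\label{ueq}
(u_t-g,\tilde v)-(u\otimes u,\nabla\tilde v)+\mu(\nabla u_*,\nabla\tilde v)\approx\langle F,\tilde v\circ Y\rangle .
\end{equation}

\emph{Step 2: the time difference.} Write $u_*-u=\nabla\times P$, where $P=\Psi((b_*)_+^2-b_+^2)$. The field $P$ depends on $t$ and on $e$. With $e$ frozen, $|\partial_tP|\le C\rho$. With $t$ frozen, the map $e\mapsto b_*$ is uniformly Lipschitz in the maximum norm. So $e\mapsto P$ has Lipschitz constant $C\eta$. By \eqref{scheme} and \eqref{l3}, $\|d_te^{n-1}\|_{L^\infty}\le Ch^{-5/8}$. It follows that
\[
|d_tP^n|\le C(\rho+\eta h^{-5/8})\one_U\le Ch^{1/4}\one_U\le C\Upsilon .
\]
Using \eqref{dtu}, we conclude that
\[
(d_tV^n,v)_h=(d_tu^n,\cI v)+(d_tP^n,\nabla\times\cI v)\approx(u_t,\tilde v).
\]

\emph{Step 3: the spatial terms.} By \eqref{ustar}, the oscillation of $\nabla u_*$ on balls of radius $Ch$ is at most $C\Upsilon$. Two local means of $\nabla u_*$ therefore differ by at most $C\Upsilon$. Lemma \ref{rec}(b) gives $(\nabla_hV^n,\nabla_hv)_h\approx(\nabla u_*,\nabla\tilde v)$.

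Likewise, $\mathcal P_jV_i^{n-1}\,\mathcal P_iV_j^{n-1}$ differs from any local mean of $u_iu_j$ by at most $C(h+\rho\one_U)$. Summation by parts gives $(N_h(V^{n-1}),v)_h\approx-(u\otimes u,\nabla\tilde v)$.

In view of \eqref{ueq}, the expression \eqref{res} is thus
\[
\approx\langle F,\tilde v\circ Y\rangle+\langle\sigma_h[X^{n-1}],\nabla_\tau(\cJ v\circ X_h)\rangle .
\]
By \eqref{force} and \eqref{gap}, this is bounded by $C\langle\gap v,1\rangle\le Ch^{1/2}\|\nabla_hv\|_{1/\omega}$. \qed

\section{Proofs of the weighted estimates}
\begin{proof}[Proof of Lemma \ref{norms}]
(a) In three dimensions Hardy's inequalities give
\[
\|f/\gamma\|\le C\|f\|_{H^1},\qquad\|f\|\le C(\|\gamma f\|+\|\gamma\nabla f\|).
\]
The dual form of the first is $\|f\|_{H^{-1}}\le C\|\gamma f\|$. With the product rule and $\|1/\gamma\|_{L^2(\Omega)}\le C$, they give all the claims on $\Omega$.

The usual trace theorem bounds $(\gamma_jf)\circ X$ in $H^{1/2}$. On $\Sigma$, the fractional Hardy inequality reads $\|\gamma^{-1/2}\psi\|\le C\|\psi\|_{H^{1/2}}$. By duality and the $W^{1,1}$ trace theorem,
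\[
\|f\circ X\|_{H^{-1/2}}^2\le C\int_\Sigma\gamma|f\circ X|^2\le C\big\|\gamma|f|^2\big\|_{W^{1,1}}\le C\|f\|_{[1]}^2 .
\]
The same argument applies to $X_\rho$. Indeed, $\gamma_j\circ X_\rho-\gamma_j\circ X$ is $\rho$ times a uniformly smooth function, and $\rho\le r$.

(b) The first bound follows from the embedding $H^{1/2}\subset L^4$. Since $1/\gamma$ is bounded in $L^{20/11}(\Sigma)$, it implies $\|\psi\|_{L^{5/4}}\le C\|\psi\|_{[1/2]}$. For $f=f_*+\sum_j\gamma_jf_j$ we get
\[
\langle|f|,|\psi|\rangle\le\|f_*\|_{L^5}\|\psi\|_{L^{5/4}}+\sum_j\|f_j\|\,\|\gamma\psi\|,
\]
and we use $H^1\subset L^5$.

(c) We follow Stein \cite{Stein}. The operator has the bounded symbol $\sin(k_i/2)\sin(k_j/2)/\sum_l\sin^2(k_l/2)$ for $k\in[-\pi,\pi]^3$. Its derivatives of order $a$ are $O(|k|^{-a})$. Dyadic decomposition and summation by parts bound the kernel by $C(h+|x|)^{-3}$. Let $\Omega_l=\{2^lr\le\gamma<2^{l+1}r\}$. The norm of the operator from $l^2(\Omega_l)$ to $l^2(\Omega_{l'})$ is at most $C2^{-3|l-l'|/2}$. For $|l-l'|\le1$ this follows from the bound on the symbol, and otherwise from the bound on the kernel. The weight changes this norm by a factor of at most $C2^{(2+\kappa)|l-l'|/2}$. Since $\kappa<1$, Schur's test applies.
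\end{proof}

\begin{proof}[Proof of Lemma \ref{layer}]
Write $S=G\mathcal T^*$, where $G=\mathbb P(-\Delta)^{-1}$ and $\mathcal Tf=f\circ X_\rho$. By the trace theorem, $\mathcal T^*$ maps $H^{-1/2}$ into $H^{-1}$ and $H^{-3/2}$ into $H^{-2}$. Hence $S$ maps $H^{-1/2}$ into $H^1$ and $H^{-3/2}$ into $L^2$. Moreover,
\[
\gamma_jS\psi=S\big((\gamma_j\circ X_\rho)\psi\big)+[\gamma_j,G]\mathcal T^*\psi,
\]
and the commutator has order $-3$. This gives $\|S\psi\|_{[1]}\le C\|\psi\|_{[-1/2]}$. It also bounds $\gamma_jS\psi$ in $H^2$ on each side of $\Gamma_\rho$ by $C\|\psi\|_{[1/2]}$. The product rule then gives the bound on $\tn{S\psi}$. The last claim follows from $\partial_tS\psi=-\sum_i\partial_iS(\psi\,\partial_tX_{\rho,i})$.
\end{proof}

\end{document}
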